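\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Open Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\open}{\texttt{open}}
\newcommand{\dist}{\mathit{dist}}

\title{Dual Fitting at a Fixed Point:\\ The Integrality Gap of $k$-Median Is at Most $2.15$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In the $k$-Median problem one selects $k$ facilities in a metric space so as to minimize the total distance from the clients to the selection. Its approximation threshold was recently shown to be $1+2/e$, but the integrality gap of its natural LP relaxation is still unknown. The gap is at least $2$. To our knowledge, the best published upper bound is the factor $3$ of Archer, Rajagopalan, and Shmoys [ESA'03]. The algorithms with a ratio below $3$ do not bound the gap, because they open extra facilities and get rid of them by a comparison with the integral optimum.

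We show that the integrality gap is at most $2.15$. The bound is Lagrangian Multiplier Preserving (LMP): if the facilities also have opening costs, some set of at most $k$ facilities costs no more than the fractional opening cost plus $2.15$ times the fractional connection cost.

The proof uses no bipoint solution. Clients bid for facilities according to their dual values, and we only consider sets of $k$ facilities that collect the largest total bid. A fixed-point theorem couples the dual values with a distribution over such sets. At the fixed point, either the dual solution pays for the primal one, or all the contributors of some tight facility run a deficit. The triangle inequality rules out the second alternative. The argument is existential, and it does not reach the lower bound of $2$.
\end{abstract}

\section{Introduction}

An instance of $k$-Median consists of clients $C$, facilities $F$, a metric $\dist$ on $C\cup F$, and an integer $k\ge 1$. A solution is a nonempty set $S\subseteq F$ with $|S|\le k$, and its cost is $d(S):=\sum_{j\in C}\dist(j,S)$. In Uncapacitated Facility Location (UFL) there is no bound on $|S|$, and one also pays $\open(S):=\sum_{i\in S}\open(i)$. The two problems are linked by the Lagrangian relaxation of Jain and Vazirani \cite{JV01}. An algorithm for UFL is an LMP $\rho$ approximation if its total cost is at most the opening cost plus $\rho$ times the connection cost of any solution. Such an algorithm yields a \emph{bipoint solution} for $k$-Median, that is, a $\rho$ approximate convex combination of two solutions with $k$ facilities on average.

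The LMP factor is now understood. Jain, Mahdian, and Saberi \cite{JMS02} obtained $2$. Cohen-Addad, Grandoni, Lee, and Schwiegelshohn \cite{CGLS23} were the first to go below $2$. They compared with the integral optimum, and asked for a similar guarantee relative to a natural LP. The iterative rounding of Byrka et al.\ \cite{BGH26a,BGH26b}, as refined in \cite{OAI26} (see also \cite{HMM26}), achieves the optimal factor $1+2/e$ relative to the LP.

The step from $k$ facilities on average to $k$ facilities is less well understood. Li and Svensson \cite{LS16} showed that $O(1)$ extra facilities can be removed at a negligible loss \emph{relative to the integral optimum}. The approximation factors below $3$, from $1+\sqrt3+\eps$ \cite{LS16} to $2+\eps$ \cite{CGLSS25} and $1+2/e+\eps$ \cite{OAI26}, rely on this step or on a substitute for it. No such step exists relative to the LP. Take a star with $k+1$ leaves and unit edges, a client at each leaf, and a facility at each vertex. The optimum is $2$ (for $k\ge 2$), while opening $1/k$ of the center and $1-1/k$ of each leaf costs only $1+1/k$ \cite{JMS02}. So the following classical question survives the recent progress.

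\begin{problem}\label{op:gap}
What is the integrality gap of the natural LP relaxation of $k$-Median? Is it equal to $2$?
\end{problem}

To our knowledge, the best published upper bound is $3$, proved in 2003 by Archer, Rajagopalan, and Shmoys \cite{ARS03}.

\subsection{Our Results}

We narrow the range from $[2,3]$ to $[2,2.15]$. We allow client weights and opening costs, so that the result is an LMP guarantee under a hard cardinality constraint. The relaxation \eqref{eq:LP} and the notation are given in Section \ref{sec:prelim}.

\begin{theorem}\label{thr:main}
For every feasible solution $(x,y)$ of \eqref{eq:LP} there is a nonempty $S\subseteq F$ with $|S|\le k$ and
\[
\open(S)+d(S)\le \open(y)+2.15\, d(x).
\]
In particular, the integrality gap of the natural LP relaxation of $k$-Median is at most $2.15$.
\end{theorem}

The same factor holds for all the clients simultaneously, in expectation.

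\begin{corollary}\label{cor:lottery}
For every feasible solution $(x,y)$ of \eqref{eq:LP} there is a distribution over nonempty sets $S$ of at most $k$ facilities such that $\E[\dist(j,S)]\le 2.15\sum_{i\in F}x_{ij}\dist(i,j)$ for every $j\in C$.
\end{corollary}

We stress two limitations. We do not settle Open Problem \ref{op:gap}: the constant $2.15$ is not optimized, but we do not know how to bring it down to $2$. Moreover, like the bound of \cite{ARS03}, ours does not come with a polynomial-time rounding algorithm.

The main new ingredient is the way the dual solution is found. The usual approach fixes a price $\lambda$ for a facility and then tries to control the number of open facilities, which jumps as $\lambda$ varies. We fix the number of facilities and derive the price from it. Each client turns its dual value into bids for the nearby facilities. If the best $k$ facilities collect a total of $M$, we take $M/k$ as the price. This price is continuous in the dual values, although the best set is not. Furthermore, \emph{every} best set is exactly paid at this price, and no additional facility is overpaid. This lets us apply Kakutani's theorem. What remains is a statement about a single facility, which takes the place of a factor-revealing LP.

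\subsection{Related Work}

\paragraph{$k$-Median.} The first constant bound on the gap, $6\frac23$, is due to Charikar, Guha, Tardos, and Shmoys \cite{CGTS02}. Bipoint rounding gives $6$ \cite{JV01} and $4$ \cite{JMS02}. Charikar and Li \cite{CL12} gave a polynomial-time dependent rounding with factor $3.25$. The work closest to ours is \cite{ARS03}. There, taking a \emph{maximum} independent set in the algorithm of \cite{JV01} makes the number of facilities change in unit steps. We too control the cardinality by an extremal choice, though of a different kind. With $k+O_\eps(1)$ facilities the gap drops below $2$ \cite{BGH26b}, and in fact to $1+2/e+\eps$ \cite{OAI26}. Per-client guarantees as in Corollary \ref{cor:lottery} were studied by Harris et al.\ \cite{HLPST19}. Deriving them from a weighted bound by duality is standard \cite{CV02}.

\paragraph{Facility Location.} The approximation threshold of UFL is $1.463\ldots$ \cite{GK99,OAI26,HMM26}. Paying for facilities with bids, and certifying the cost with a dual solution for scaled distances, goes back to \cite{JV01,JMS02}. Bids that are not linear in the distance were used by Buhai et al.\ \cite{B26} within the greedy algorithm of \cite{JMS02}.

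\subsection{Preliminaries}\label{sec:prelim}

\paragraph{The LP relaxation.} Each client $j$ has a weight $w_j>0$, and each facility $i$ has a cost $\open(i)\ge0$. From now on $d(S):=\sum_j w_j\dist(j,S)$. The relaxation minimizes $\open(y)+d(x)$, where $\open(y):=\sum_i\open(i)y_i$ and $d(x):=\sum_{i,j}w_j\dist(i,j)x_{ij}$, subject to
\begin{equation}\label{eq:LP}
\sum_{i\in F}x_{ij}=1\quad\forall j\in C,\qquad 0\le x_{ij}\le y_i\quad \forall i\in F,\ j\in C,\qquad \sum_{i\in F}y_i\le k.\tag{LP}
\end{equation}
We write $(z)_+:=\max\{z,0\}$ and $\rho:=2.15$. Suppose that $\lambda\ge 0$ and $\alpha\in\mathbb R^C$ satisfy
\begin{equation}\label{eq:dual}
\sum_{j\in C}w_j\big(\alpha_j-\rho\,\dist(i,j)\big)_+\le\open(i)+\lambda\qquad\forall i\in F.
\end{equation}
Multiplying by $y_i\ge x_{ij}$ and summing over $i$, we get, for every feasible $(x,y)$,
\begin{equation}\label{eq:weak}
\sum_{j\in C} w_j\alpha_j\le \open(y)+\rho\, d(x)+\lambda k.
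\end{equation}
A facility $i$ is \emph{tight} if \eqref{eq:dual} holds with equality. Its \emph{contributors} are the clients with $\alpha_j>\rho\,\dist(i,j)$.

\paragraph{Dummy facilities.} We add to $F$ a set of $k$ dummy facilities with opening cost $0$, each at a large distance $R$ from all other points. Setting their variables to $0$ keeps $(x,y)$ feasible. For $R$ large enough, dropping the dummies from a set that contains a real facility does not change its cost. Also, any single real facility is cheaper than a set of dummies. Hence it suffices to prove Theorem \ref{thr:main} for the extended instance. We let $\mathcal S$ be the family of its sets of exactly $k$ facilities.

\paragraph{Fixed points.} We use Kakutani's theorem \cite{K41}. Let $X\subseteq\mathbb R^n$ be nonempty, compact, and convex. If $\Gamma$ maps each point of $X$ to a nonempty convex subset of $X$ and has a closed graph, then $z\in\Gamma(z)$ for some $z\in X$.

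\paragraph{Organization.} Section \ref{sec:fixed} constructs the dual solution. Section \ref{sec:star} analyzes a single facility, with some computations deferred to Section \ref{sec:omitted}. Section \ref{sec:gap} combines the two.

\section{A Fixed-Point-Based Dual Solution}\label{sec:fixed}

A client with dual value $a\ge0$ makes the following \emph{bid}, per unit of weight, to a facility at distance $r$:
\[
\beta(a,r):=\Big(\min\big\{a-1.65\,r,\ \tfrac{10}{3}(a-2r)\big\}\Big)_+ .
\]
This function is continuous and nonincreasing in $r$. It is positive exactly when $r<a/2$, and it equals $a-1.65r$ when $r\le a/\rho$. A client only pays its closest open facility. Accordingly, for $\alpha\in\mathbb R_{\ge0}^C$ we define
\[
G_\alpha(S):=\sum_{j\in C}w_j\,\beta\big(\alpha_j,\dist(j,S)\big)-\open(S),\qquad M(\alpha):=\max_{S\in\mathcal S}G_\alpha(S).
\]
The function $M$ is continuous, and $M\ge0$ because of the dummy facilities. We call $S\in\mathcal S$ \emph{$\alpha$-optimal} if $G_\alpha(S)=M(\alpha)$.

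\begin{lemma}\label{lem:add}
If $S$ is $\alpha$-optimal, then for every $o\in F$,
\[
\sum_{j\in C}w_j\Big(\beta\big(\alpha_j,\dist(j,o)\big)-\beta\big(\alpha_j,\dist(j,S)\big)\Big)_+\le\open(o)+\frac{M(\alpha)}k .
\]
\end{lemma}
\begin{proof}
If $o\in S$ the left-hand side is $0$. Otherwise let $S'=S\cup\{o\}$, and assign each client to a closest facility of $S'$. Define the profit of $i\in S'$ as the weighted bids of its clients minus $\open(i)$. The profits sum to $G_\alpha(S')$, so some $i\in S'$ has profit at most $G_\alpha(S')/(k+1)$. Since bids are nonnegative,
$M(\alpha)\ge G_\alpha(S'\setminus\{i\})\ge\frac k{k+1}G_\alpha(S')$. Thus $G_\alpha(S')-G_\alpha(S)\le M(\alpha)/k$, which is the claim.
\end{proof}

The dual value of a client should cover both its connection cost and its bid. For a distribution $\mu$ on $\mathcal S$, the \emph{deficit} of client $j$ is
\[
\delta_j(\alpha,\mu):=\E_{S\sim\mu}\big[\dist(j,S)+\beta(\alpha_j,\dist(j,S))\big]-\alpha_j .
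\]

\begin{lemma}\label{lem:fixed}
For every $\eta>0$ there are $\alpha\ge 0$ and a distribution $\mu$ on $\alpha$-optimal sets such that \eqref{eq:dual} holds with $\lambda=M(\alpha)/k+\eta$, and one of the following is true:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item no client has a positive deficit;
\item there is a tight facility all of whose contributors have a positive deficit.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be larger than all distances, and let $\lambda(\alpha):=M(\alpha)/k+\eta>0$. For $\lambda>0$ let $P(\lambda)$ be the set of vectors in $[0,A]^C$ that satisfy \eqref{eq:dual}. This set is compact and convex, and it contains $0$. Let $X$ be the product of $[0,A]^C$ and the simplex of distributions on $\mathcal S$. Define $\Gamma(\alpha,\mu)$ as the set of pairs $(\alpha',\mu')\in X$ such that
\[
\alpha'\text{ maximizes }\sum_j\delta_j(\alpha,\mu)\,\alpha'_j\text{ over }P(\lambda(\alpha)),\quad\text{and}\quad\mu'\text{ is supported on $\alpha$-optimal sets.}
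\]
These sets are nonempty and convex.

We check that the graph of $\Gamma$ is closed. The functions $\delta_j$, $\lambda(\cdot)$, and $\alpha\mapsto G_\alpha(S)$ are continuous. So the condition on $\mu'$ and the feasibility of $\alpha'$ pass to limits. If $\lambda_n\to\lambda>0$, then every $z\in P(\lambda)$ is the limit of the points $\min\{1,\lambda_n/\lambda\}\,z\in P(\lambda_n)$. So the optimality of $\alpha'$ passes to limits as well.

Let $(\alpha,\mu)$ be a fixed point of $\Gamma$, and suppose that both (i) and (ii) fail. Pick $j_0$ with $\delta_{j_0}>0$. Since $r+\beta(a,r)\le a$ whenever $r\le a$, we have $\alpha_{j_0}<A$. Set $\alpha_j$ to $0$ for all clients with $\delta_j\le0$. With the coefficients $\delta_j$ held fixed, this does not decrease $\sum_j\delta_j\alpha_j$. Every tight facility loses a contributor, so all the constraints \eqref{eq:dual} become strict. We can now increase $\alpha_{j_0}$ slightly, which contradicts the optimality of $\alpha$.
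\end{proof}

\section{A Bound for a Single Facility}\label{sec:star}

In this section we develop the tool that excludes alternative (ii). Fix $\alpha$, a distribution $\mu$ on $\mathcal S$, and a facility $o$ with a nonempty set $Q$ of contributors. Let $S\sim\mu$ and $D:=\dist(o,S)$. For $j\in Q$ define the numbers
\[
d_j:=\dist(j,o),\qquad h_j:=\alpha_j-d_j,\qquad p_j:=\alpha_j-\rho d_j=h_j-1.15d_j>0,
\]
and, with $r_j:=\dist(j,S)$, the random variables
\[
Y_j:=\big(\beta(\alpha_j,d_j)-\beta(\alpha_j,r_j)\big)_+-p_j,\qquad Z_j:=r_j+\beta(\alpha_j,r_j)-\alpha_j .
\]
Thus $Y_j$ is what $j$ offers for adding $o$ to $S$, minus its contribution to the constraint \eqref{eq:dual} of $o$. The deficit of $j$ is $\E[Z_j]$.

\begin{lemma}\label{lem:star}
If $\E[Z_j]>0$ for all $j\in Q$, then there is a function $\theta\ge0$ such that $\E[\theta(D)]>0$ and $\E[\theta(D)Y_j]\ge0$ for all $j\in Q$.
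\end{lemma}

\paragraph{High-level overview.} A client far from $S$ offers more than its contribution. A client near $S$ may offer less, but then it typically has a surplus, that is, $Z_j<0$. So a client with a deficit should often be far from $S$, and $\theta$ should stress the large values of $D$.

The difficulty is that the surplus vanishes when $r_j=0$. A client may have $r_j=0$, and hence $D=d_j$, almost always, and owe its deficit to an arbitrarily rare event. Then $\theta$ must give this event a constant share of the weight. Clients closer to $o$ may offer nothing during that event, so the typical outcomes need a constant share too. We therefore mix two functions, in a proportion that depends on $\mu$.

\paragraph{A pointwise criterion.} We drop the index $j$ when a single client is considered. By the triangle inequality, $|D-d|\le r\le D+d$. Also $\beta(\alpha,d)=\alpha-1.65d=p+d/2$. Let
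\[
u(D):=\min\Big\{h-1.15d,\ \ h+2.15d-1.65D,\ \ 9.5d-\tfrac{10}3(2D-h)\Big\}.
\]
The first term is $p$, and the second is $p-1.65(D-2d)$.

\begin{lemma}\label{lem:crit}
Suppose $\E[Z]\ge0$. Let $T\ge0$ and $\chi$ be functions, and let $\nu\ge0$, such that for all real $D\ge0$
\begin{align}
\tfrac d2\,T(D)+\chi(D)&\ge\nu\,(D-h),\tag{far}\label{eq:far}\\
u(D)\,T(D)-\chi(D)&\le0.65\,\nu\,|D-d|.\tag{near}\label{eq:near}
\end{align}
Then $\E[T(D)Y+\chi(D)]\ge0$.
\end{lemma}
\begin{proof}
If $r\ge\alpha/2$, then $Y=d/2$ and $Z=r-\alpha\le D-h$. If $r<\alpha/2$, then $Z\le-0.65r\le-0.65|D-d|$. In this case also $-Y=\min\{p,\beta(\alpha,r)-d/2\}\le u(D)$, by $r\ge D-d$. So $TY+\chi\ge\nu Z$ in every outcome.
\end{proof}

\paragraph{Inner and outer clients.} All our quantities scale linearly with the distances and $\alpha$. Hence we may assume that
\begin{equation}\label{eq:norm}
\max_{j\in Q}\max\{d_j,\ \tfrac47h_j\}=1 .
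\end{equation}
A client is \emph{inner} if $d\le7/8$, and \emph{outer} otherwise. We always write $t:=D-1$, and we use the following functions of $D$:
\begin{align*}
\varphi&:=\min\{1,(8D-7)_+\}, & T_0&:=\varphi+2t_++16t_+^2, & T_1&:=t_+^2,\\
I&:=\mathbf 1[D\ge\tfrac78], & g&:=\min\{t,\tfrac14\}\cdot\mathbf 1[0\le t\le1],\\
\psi_1&:=(t-0.15)_+-0.65(-t)_+, & \psi_2&:=\max\{t-\tfrac34,\,-0.65\,t_+\}.
\end{align*}
In the next two lemmas the client satisfies $d\le1$, $h\le7/4$, $p>0$, and $\E[Z]\ge0$.

\begin{lemma}\label{lem:outer}
For an outer client there is $c\ge0$ such that $\E[T_1Y]\ge c\,\E[g]$ and $\E[T_0Y]\ge-c\,\E[I]$.
\end{lemma}
\begin{proof}
Let $f:=\varphi(d)=8d-7$ and $c:=pf$. Note that $h>1$ and $p<1$. For $t>1$ we have $u\le p-1.65(t-1)\le p(2-t)$. For $t\le 1$ we have $u\le p$. Hence
\begin{equation}\label{eq:tu}
t\,u\le p\qquad\text{for all }t>0 .
\end{equation}

For the first inequality we apply Lemma \ref{lem:crit} with $T=T_1$, $\chi=-cg$, and $\nu=2dp$. Both conditions are trivial for $t\le0$, so let $t>0$. Condition \eqref{eq:far} holds because $1.15d-1\ge0.15f$, and so
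\[
\tfrac d2t^2-2dp(D-h)=\tfrac d2(t-2p)^2+2dp(1.15d-1)\ge0.3\,d\,pf\ge c/4\ge cg .
\]
Since $|D-d|\ge t$, condition \eqref{eq:near} follows from $tu+cg/t\le1.3\,dp$. For $t>1$ this is implied by \eqref{eq:tu}. For $t\le1$ we have $t+g/t\le5/4$, so $t+fg/t\le1+f/4\le1.3(7+f)/8=1.3d$.

For the second inequality we take $T=T_0$, $\chi=cI$, and $\nu=32dp$. Condition \eqref{eq:far} follows from the previous paragraph, as $T_0\ge16T_1$. Condition \eqref{eq:near} is trivial for $D<7/8$. For $D\ge7/8$ we have $u\varphi-c\le p(\varphi(D)-\varphi(d))\le8p\,|\min\{D,1\}-d|$. Moreover $u\,(2t_++16t_+^2)\le18p\,t_+$, by $u\le p$ and \eqref{eq:tu}. The sum is at most $18p|D-d|\le20.8\,dp\,|D-d|=0.65\nu|D-d|$.
\end{proof}

Inner clients satisfy the opposite pair of inequalities (proof in Section \ref{sec:omitted}).

\begin{lemma}\label{lem:inner}
For an inner client there is $c\ge0$ such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
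\item $\E[T_1Y]\ge-c\,\E[g]$;
\item if $\E[\psi_1]\ge0$, then $\E[T_0Y]\ge c\,\E[I]$;
\item if $\E[\psi_2]\ge0$, then $\E[T_1Y]\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:star}]
Let $z\in Q$ attain the maximum in \eqref{eq:norm}. As shown in the proof of Lemma \ref{lem:crit}, every outcome satisfies
\[
Z_z\le\max\{D-h_z,\ -0.65|D-d_z|\}.
\]
We have $h_z>1$ and $\E[Z_z]>0$. Hence $\Pr[D>1]>0$, and so $\E[T_1]>0$ and $\E[I]>0$.

Suppose first that $h_z=7/4$. Since $d_z\le1$, we get $Z_z\le\psi_2$, so $\E[\psi_2]>0$. Then $\theta:=T_1$ works, by Lemmas \ref{lem:outer} and \ref{lem:inner}(c).

Otherwise $d_z=1$ and $h_z>1.15$. Now $Z_z\le\psi_1$, so $\E[\psi_1]>0$. Take
\[
\theta:=\E[I]\cdot T_1+\E[g]\cdot T_0 .
\]
For an outer client, Lemma \ref{lem:outer} gives $\E[\theta Y]\ge c\,\E[I]\E[g]-c\,\E[g]\E[I]=0$. For an inner client, Lemma \ref{lem:inner}(a,b) gives the same two terms with the signs exchanged.
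\end{proof}

\section{An Improved Integrality Gap for $k$-Median}\label{sec:gap}

\begin{proof}[Proof of Theorem \ref{thr:main}]
Fix $\eta>0$, and take $\alpha$, $\mu$, and $\lambda=M(\alpha)/k+\eta$ from Lemma \ref{lem:fixed}. Suppose that alternative (ii) holds for a facility $o$ with contributors $Q$. Then $\sum_{j\in Q}w_jp_j=\open(o)+\lambda>0$, so $Q\ne\emptyset$. By Lemma \ref{lem:add}, every $S$ in the support of $\mu$ satisfies
\[
\sum_{j\in Q}w_jY_j\le\open(o)+\frac{M(\alpha)}k-\big(\open(o)+\lambda\big)=-\eta .
\]
With $\theta$ as in Lemma \ref{lem:star}, we obtain the contradiction $0\le\sum_{j\in Q}w_j\E[\theta(D) Y_j]\le-\eta\,\E[\theta(D)]<0$.

So no client has a positive deficit. Every $S$ in the support has $G_\alpha(S)=M(\alpha)$, and therefore
\begin{align*}
\E[\open(S)+d(S)]&=\sum_jw_j\,\E\big[\dist(j,S)+\beta(\alpha_j,\dist(j,S))\big]-M(\alpha)\\
&\le\sum_jw_j\alpha_j-M(\alpha)\overset{\eqref{eq:weak}}{\le}\open(y)+\rho\,d(x)+k\eta .
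\end{align*}
The cheapest set in $\mathcal S$ satisfies this bound for every $\eta>0$, and hence also for $\eta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lottery}]
Let $C_j:=\sum_ix_{ij}\dist(i,j)$, and let $w$ be a probability vector on $C$. Apply Theorem \ref{thr:main} with zero opening costs to the clients of positive weight. This gives a set $S$ with $|S|\le k$ and $\sum_jw_j(\dist(j,S)-\rho C_j)\le0$. By the minimax theorem, some distribution over such sets has $\E[\dist(j,S)]-\rho C_j\le0$ for all $j$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ARS03} A.~Archer, R.~Rajagopalan, and D.~B. Shmoys. Lagrangian relaxation for the $k$-median problem: new insights and continuity properties. In \emph{ESA}, 2003.
\bibitem{B26} R.-D. Buhai, V.~Cohen-Addad, H.~Fleischmann, A.~Gupta, A.~Jub\'es Monforte, M.~R. Pittu, M.~Stouras, O.~Svensson, and L.~Vogl. A better-than-2 approximation for $k$-median, Part I: The power of general bids. arXiv:2610.18144, 2026.
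\bibitem{BGH26a} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.
\bibitem{BGH26b} J.~Byrka, Y.~Guo, Y.~S. Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan, and Z.~Wang. Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229, 2026.
\bibitem{CV02} R.~Carr and S.~Vempala. Randomized metarounding. \emph{Random Structures \& Algorithms}, 20(3), 2002.
\bibitem{CGTS02} M.~Charikar, S.~Guha, \'E.~Tardos, and D.~B. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. \emph{J. Comput. Syst. Sci.}, 65(1), 2002.
\bibitem{CL12} M.~Charikar and S.~Li. A dependent LP-rounding approach for the $k$-median problem. In \emph{ICALP}, 2012.
\bibitem{CGLS23} V.~Cohen-Addad, F.~Grandoni, E.~Lee, and C.~Schwiegelshohn. Breaching the 2 LMP approximation barrier for facility location with applications to $k$-median. In \emph{SODA}, 2023.
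\bibitem{CGLSS25} V.~Cohen-Addad, F.~Grandoni, E.~Lee, C.~Schwiegelshohn, and O.~Svensson. A $(2+\eps)$-approximation algorithm for metric $k$-median. In \emph{STOC}, 2025.
\bibitem{GK99} S.~Guha and S.~Khuller. Greedy strikes back: improved facility location algorithms. \emph{J. Algorithms}, 31(1), 1999.
\bibitem{HMM26} M.~Hajiaghayi, M.~Mahdian, and V.~Mirrokni. Metric facility location at the approximation threshold. arXiv:2611.35229, 2026.
\bibitem{HLPST19} D.~G. Harris, S.~Li, T.~Pensyl, A.~Srinivasan, and K.~Trinh. Approximation algorithms for stochastic clustering. \emph{J. Mach. Learn. Res.}, 20, 2019.
\bibitem{JMS02} K.~Jain, M.~Mahdian, and A.~Saberi. A new greedy approach for facility location problems. In \emph{STOC}, 2002.
\bibitem{JV01} K.~Jain and V.~V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. \emph{J. ACM}, 48(2), 2001.
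\bibitem{K41} S.~Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math. J.}, 8(3), 1941.
\bibitem{LS16} S.~Li and O.~Svensson. Approximating $k$-median via pseudo-approximation. \emph{SIAM J. Comput.}, 45(2), 2016.
\bibitem{OAI26} OpenAI. The approximation threshold for metric $k$-median. Preprint, \url{github.com/openai/math}, September 2026.
\end{thebibliography}

\appendix

\section{Omitted Proofs from Section \ref{sec:star}}\label{sec:omitted}

We prove Lemma \ref{lem:inner}. Throughout, $0\le d\le7/8$ and $h\le7/4$. Each part is an application of Lemma \ref{lem:crit}, so from now on $D=1+t$ is a real variable.

We define three functions $N,\gamma,K$ of $h$ by the following table. They are affine between consecutive rows, and constant for $h\le0.575$.
\[
\begin{array}{c|c|ccc}
\text{row}&h&N&\gamma&K\\\hline
1&0.575&0&0&5\\
2&0.775&3&0.07&5\\
3&0.875&4.4&0.16&2.5\\
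4&1&7&0.4&0\\
5&1.75&46&0.4&0
\end{array}
\]
The constant in Lemma \ref{lem:inner} is
\[
c=c(d):=\tfrac d2\,\min\big\{\gamma,\ 0.65N(\tfrac78-d)+0.08125K\big\}.
\]
It is a nonnegative concave function of $d\in[0,7/8]$. We also write $m:=h-0.575$.

We will often fix $h$ and $D$ and let $d$ vary. The function
\[
\bar u:=\min\{h-1.15d,\ h+2.15d-1.65D\}\ge u
\]
is affine in $d$ on either side of $d=D/2$. At $d=D/2$ it equals $h-0.575D=m-0.575t$. At $d=0$ it is nonpositive unless $h>1.65D$. The next claim handles that exception.

\begin{claim}\label{cl:small}
If $D\ge7/8$, then $\varphi\,u\le3.2\,d$.
\end{claim}
\begin{proof}
Since $u$ is nonincreasing in $D$, we may assume $D\le1$, so that $D=(7+\varphi)/8$. From $h\le7/4$ we get $u\le9.5d-\frac56\varphi$ and $u\le2.15d+0.30625-0.20625\varphi$. Multiplying by $\varphi\in[0,1]$ and maximizing over $\varphi$ gives $\varphi u\le27.1d^2$ and $\varphi u\le2.15d+0.114$. Use the first bound if $d\le1/9$, and the second otherwise.
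\end{proof}

\subsection{Proof of Parts (a) and (c)}

Let $\xi:=(h-1)_+\le3/4$. In both parts we use $T=T_1$ and $\nu=2d\xi$. Note that $\nu(D-h)=2d\xi(t-\xi)$, and that
\begin{equation}\label{eq:sq}
t_+^2-4\xi(t-\xi)\ge(t_+-2\xi)^2 .
\end{equation}
For $t\le0$ condition \eqref{eq:near} will be trivial, as $T=\chi=0$. For $t>0$ we use the following claim.

\begin{claim}\label{cl:T1}
Fix $h$ and $t>0$. Let $R$ be a concave function on $[0,7/8]$ with $R(0)=0$ and $R(7/8)\ge-0.65\,t^2(t-\frac34)_+$. If $t\le3/4$, assume also that
\begin{equation}\label{eq:mid}
t^2\big(\min\{h,1\}-0.575D\big)\le R(D/2)+\xi D^2/8 .
\end{equation}
Then $t^2u\le1.3\,\xi\,d(D-d)+R(d)$ for all $d\in[0,7/8]$.
\end{claim}
\begin{proof}
If $h>1.65D$, then $\xi>0.65$ and $t<0.061$, and $R\ge0$ by concavity. By Claim \ref{cl:small} and $D-d\ge1/8$, we get $t^2u\le0.02d\le1.3\,\xi\,d(D-d)$.

Let $h\le1.65D$. We prove the inequality with $\bar u$ in place of $u$. Its right-hand side is concave in $d$. So it suffices to check $d=0$, $d=7/8$, and, if $t\le3/4$, also $d=D/2$.
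\begin{itemize}[itemsep=0pt]
\item At $d=0$ we have $\bar u\le0$.
\item At $d=D/2$ we have $\bar u=\xi+\min\{h,1\}-0.575D$. Since $t/D\le3/7$, we have $t^2\xi\le0.2\,\xi D^2$. Adding \eqref{eq:mid} gives $t^2\bar u\le0.325\,\xi D^2+R(D/2)$, as required.
\item At $d=7/8$ we have $\bar u\le\xi-1.65(t-\frac34)_+$. Moreover $t\,(\xi-(t-\frac34)_+)\le\xi$. This is clear for $t\le1$, and for $t>1$ the left-hand side is at most $t\,\xi(2-t)$. Hence $t^2\bar u\le\xi t-0.65\,t^2(t-\frac34)_+$, and $\xi t\le1.3\,\xi\,d(D-d)$.\qedhere
\end{itemize}
\end{proof}

\paragraph{Part (a).} Take $\chi=cg$. Condition \eqref{eq:far} follows from \eqref{eq:sq}. For \eqref{eq:near} we apply Claim \ref{cl:T1} with $R(d)=c(d)g$. Only \eqref{eq:mid} needs a proof. For $h\ge1$ the value $c(d)$ is at least its value at $h=1$, so we may assume $h\le1$. Then \eqref{eq:mid} reads
\begin{equation}\label{eq:a}
4t\max\{1,4t\}\,(m-0.575t)\le(1+t)\min\big\{\gamma,\ 0.325N(\tfrac34-t)+0.08125K\big\},\qquad 0<t\le\tfrac34 .
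\end{equation}
This is trivial for $m\le0$. Between consecutive rows, the left-hand side is affine in $h$ and the right-hand side is concave in $h$. So it remains to check rows 2, 3, and 4, where $m=0.2$, $0.3$, and $0.425$. The minimum in \eqref{eq:a} equals $\gamma$ in rows 2 and 3, and also in row 4 when $t\le1/4$.

For $t\le1/4$ the left-hand side is at most $4m^2/2.3$, which is at most $\gamma$ in all three rows. For $t\ge1/4$ it equals $16t^2(m-0.575t)\le7.2m^3$, which is at most $1.25\gamma$ in rows 2 and 3. For row 4 and $1/4\le t\le3/4$, expanding gives
\begin{align*}
0.4(1+t)-16t^2(0.425-0.575t)&\ge9.2(t-0.46)^2(t+0.18)+0.049-0.024t>0,\\
2.275(1+t)(\tfrac34-t)-16t^2(0.425-0.575t)&\ge9.2(t-0.69)^2(t+0.38)+0.125(t-0.5)^2\ge0 .
\end{align*}

\paragraph{Part (c).} Take $\chi=-\kappa\frac d2\psi_2$, where $\kappa=3/4$ if $\xi\le1/4$, and $\kappa=0$ otherwise. Lemma \ref{lem:crit} will give $\E[T_1Y]\ge\kappa\frac d2\E[\psi_2]\ge0$.

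Condition \eqref{eq:far} follows from \eqref{eq:sq} if $\kappa=0$, and also if $t\le3/4$, since then $\psi_2\le0$. In the remaining case it follows from \eqref{eq:sq} and $(t-2\xi)^2\ge(t-\frac12)^2\ge t-\frac34=\psi_2$.

For \eqref{eq:near} we apply Claim \ref{cl:T1} with $R(d)=-\kappa\frac d2\psi_2$. The condition on $R(7/8)$ holds because $0.65t^2\ge\frac34\cdot\frac7{16}$ for $t>3/4$. For $t\le3/4$, the left-hand side of \eqref{eq:mid} is at most $0.575\,t^2(\frac34-t)$, and $0.575\,t(\frac34-t)\le0.081$. If $\xi>1/4$, then $0.081t\le D^2/32\le\xi D^2/8$. If $\xi\le1/4$, then $R(D/2)=\frac3{16}D\min\{\frac34-t,\,0.65t\}$. In this case \eqref{eq:mid} follows from $0.575t^2\le\frac3{16}(1+t)$ and $0.081\le\frac3{16}\cdot0.65$.

\subsection{Proof of Part (b)}

We take $T=T_0$, $\chi=-cI-K\frac d2\psi_1$, and $\nu=N\frac d2$. Lemma \ref{lem:crit} will give $\E[T_0Y]\ge c\,\E[I]+K\frac d2\E[\psi_1]\ge c\,\E[I]$.

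\paragraph{Condition \eqref{eq:far}.} Since $c\le\gamma d/2$, it suffices to show that
\[
\Phi(D):=T_0-\gamma I-K\psi_1-N(D-h)\ge0 .
\]
Define
\[
V:=\Phi(\tfrac78)=0.08125K-\gamma-N(\tfrac78-h),\qquad W:=1-\gamma+N(h-1)-\tfrac1{64}(N-2)^2 .
\]
Parametrize each interval between two rows affinely by $s\in[0,1]$. Then
\[
\begin{array}{c|l|l}
\text{rows}&V&W\\\hline
1\text{--}2&0.40625-0.97s+0.6s^2&0.9375-1.1575s+0.459375s^2\\
2\text{--}3&0.03625-0.133125s+0.14s^2&0.239375-0.14875s+0.109375s^2\\
3\text{--}4&0.043125+0.106875s+0.325s^2&0.2-0.21s+0.219375s^2\\
4\text{--}5&0.475+10.125s+29.25s^2&0.209375-0.84375s+5.484375s^2
\end{array}
\]
For $h\le0.575$ the values are those of row 1. Minimizing these quadratics shows that $V\ge0$ and $W\ge0.1$ for all $h$.

For $D<7/8$ we have $\Phi(D)\ge V$. For $0\le t\le0.15$, completing the square gives $\Phi\ge W$. Since $\Phi$ is affine on $[7/8,1]$, it is nonnegative there too. For $t\ge0.15$, completing the square gives
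\[
\Phi\ge W-\tfrac1{64}K\,(2N+K-13.6).
\]
This is positive, because $K\le5$, and $2N+K\le14$ whenever $K>0$.

\paragraph{Condition \eqref{eq:near}.} For $D<7/8$ it holds because $T_0=I=0$ and $\psi_1\le0$. For $D\ge7/8$ we must show
\begin{equation}\label{eq:b}
u\,T_0+c+K\tfrac d2\psi_1\le0.325\,N\,d(D-d).
\end{equation}
The main case is $d=D/2$. As $c\le\gamma d/2$, it is covered by the following claim.

\begin{claim}\label{cl:main}
For all $D\ge7/8$ and $h\le7/4$, one has $T_0\cdot(m-0.575t)\le\frac D4\,(0.325ND-\gamma-K\psi_1)$.
\end{claim}
\begin{proof}
Both sides are affine in $h$ between consecutive rows. Below row 1, lowering $h$ only lowers the left-hand side. So it suffices to check the five rows.

Let $t\ge0$. The right-hand side minus the left-hand side equals $9.2t^3+q_1(t)$ for $t\le0.15$, and $9.2t^3+q_2(t)$ for $t\ge0.15$, where
\[
\begin{array}{c|l|l}
\text{row}&q_1&q_2\\\hline
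1&0.575t+1.15t^2&0.1875-0.4875t-0.1t^2\\
2&0.02625+0.645t-1.80625t^2&0.21375-0.4175t-3.05625t^2\\
3&0.0175+0.65t-3.2925t^2&0.11125+0.11875t-3.9175t^2\\
4&0.04375+0.7625t-5.08125t^2&q_1\\
5&2.4625+5.6t-13.9125t^2&q_1
\end{array}
\]
Write $q_1=a_0+a_1t+a_2t^2$. In every row $a_0\ge0$ and $a_2^2<4\cdot9.2\,a_1$, so $9.2t^3+q_1\ge0$ for all $t\ge0$. For $q_2$ in rows 1, 2, and 3, we use $9.2t^3\ge4.6t^2-0.575t$, which is equivalent to $t(t-\frac14)^2\ge0$. This leaves the quadratics
\[
4.5t^2-1.0625t+0.1875,\quad 1.54375t^2-0.9925t+0.21375,\quad 0.6825t^2-0.45625t+0.11125 .
\]
All three have a negative discriminant.

Let $-1/8\le t\le0$, so that $T_0=1+8t$. In row 1 the left-hand side is at most $0.575|t|$, and the right-hand side is $0.8125D|t|\ge0.7|t|$. In the other rows $m\ge0.2$, so the left-hand side is at most $m(1+8t)-0.575t\le m(1+5t)$. In these rows $0.08125N-\gamma/4\ge m$ (this is $a_0\ge0$) and $0.08125N\le4m$. Since $\psi_1\le0$, the right-hand side is at least $D\,m(1+4t)\ge m(1+5t)$.
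\end{proof}

We derive \eqref{eq:b} for all $d$ by distinguishing three cases.
\begin{enumerate}
\item $d\le D/2$ and $h\le1.65D$. Replace $u$ by $\bar u$ and $c$ by $\gamma d/2$. The left-hand side of \eqref{eq:b} becomes affine in $d\in[0,D/2]$, and the right-hand side is concave. The inequality holds at $d=0$ since $\bar u\le0$, and at $d=D/2$ by Claim \ref{cl:main}.

\item $d\le D/2$ and $h>1.65D$. Then $h>1.44375$, so $N>30$, $\gamma=0.4$, and $K=0$. Also $t<0.061$, so $\varphi\le T_0\le1.19\varphi$. By Claim \ref{cl:small}, the left-hand side is at most $(1.19\cdot3.2+0.2)d\le4.1d$. The right-hand side is at least $0.325\cdot30\cdot\frac7{16}d\ge4.2d$.

\item $7/8\le D\le2d$. Now fix $d$, replace $u$ by $p$, and let $D$ vary. The left-hand side is affine on $[7/8,1]$ and convex on $[1,\infty)$, and the right-hand side is affine. So it suffices to check $D=2d$, $D=7/8$, and, if $d\ge1/2$, also $D=1$. The point $D=2d$ is Claim \ref{cl:main}. At $D=7/8$ we have $T_0=0$ and $\psi_1=-0.08125$, so \eqref{eq:b} holds by the definition of $c$. At $D=1$ it is enough that
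\[
h-1.15d+\gamma d/2\le0.325\,N\,d(1-d)\qquad\text{for }\tfrac12\le d\le\tfrac78 .
\]
By concavity we only check the endpoints. The endpoint $d=1/2$ is Claim \ref{cl:main} at $t=0$. At $d=7/8$ it suffices that $h-1.00625+0.4375\gamma\le0.035N$. The left-hand side is negative up to row 3. In row 4 the inequality reads $0.16875\le0.245$, and in row 5 it reads $0.91875\le1.61$. Both sides are affine in between.
\end{enumerate}
This completes the proof of Lemma \ref{lem:inner}.\qed

\end{document}
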